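\documentclass[12pt,oneside,english]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Stab}{Stab}
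\DeclareMathOperator{\tp}{tp}

\title{On expansions of the integers of finite burden}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $(\Z,+,0,1,<)$ is, up to interdefinability, the only expansion of $(\Z,+,0,1)$ of finite burden that defines an infinite subset of $\N$, and the only one that does not eliminate $\exists^{\infty}$. This extends theorems of Alouf on dp-minimal expansions and proves his conjectures on finite dp-rank and on finitely generated abelian groups. We also show that in every other expansion of dp-rank $d<\omega$, the $d$-fold sumset of an infinite definable set is generic. This rests on a theorem about abelian groups of finite dp-rank, which also proves a conjecture of Eleftheriou and Peterzil.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, ``definable'' allows parameters. Given two structures on the same set, we call the second an \emph{expansion} of the first if it defines every relation that the first defines, and we call them \emph{interdefinable} if each expands the other. A structure \emph{eliminates $\exists^{\infty}$} if for each formula $\phi(x,y)$ with $|x|=1$ there is a bound on the sizes of the finite sets defined by instances of $\phi$.

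Dp-rank and burden both count the independent ways in which one element can be constrained. Burden never exceeds dp-rank, and the two agree in NIP theories. Finite burden is thus a much weaker hypothesis than dp-minimality: it puts no fixed bound on the rank, and it allows the independence property. We study the following question.

\begin{question*}
What distinguishes $(\Z,+,0,1,<)$ among the expansions of $(\Z,+,0,1)$ of finite burden?
\end{question*}

There are many such expansions, although none of the proper ones of finite dp-rank is stable \cite{CP}. Adding $n$ different $p$-adic valuations gives dp-rank $n$ \cite{AD}. Adding a dense cyclic group order gives dp-rank $1$ \cite{TW}. Adding a predicate for the squarefree integers gives a simple unstable structure of burden $1$ \cite{BT}. Once the usual order is present, however, nothing more can be added. The following fact applies in particular to structures of finite burden.

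\begin{fact}[{\cite[Corollary 2.20]{DG}}]\label{fact:DG}
Every strong expansion of $(\Z,+,0,1,<)$ is interdefinable with it.
\end{fact}

The problem is therefore to recover the order from weak traces of it. Alouf did this in the dp-minimal case. Call $S\subseteq\Z$ \emph{generic} if finitely many of its translates cover $\Z$.

\begin{fact}\label{fact:Alouf}
Let $\cZ$ be a dp-minimal expansion of $(\Z,+,0,1)$ that is not interdefinable with $(\Z,+,0,1,<)$.
\begin{enumerate}
\item \cite[Theorems 1.3 and 1.4]{A1} $\cZ$ defines no infinite subset of $\N$, and $\cZ$ eliminates $\exists^{\infty}$.
\item \cite[Theorem 1.3]{A2} Every infinite definable subset of $\Z$ is generic.
\end{enumerate}
\end{fact}

In \cite[Section 4.4]{A1} it is conjectured that (1) holds for every finite dp-rank. We prove this, without assuming NIP.

\begin{thm}\label{thm:main}
For an expansion $\cZ$ of $(\Z,+,0,1)$ of finite burden, the following are equivalent:
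\begin{enumerate}
\item $\cZ$ defines an infinite subset of $\N$.
\item $\cZ$ does not eliminate $\exists^{\infty}$.
\item $\cZ$ is interdefinable with $(\Z,+,0,1,<)$.
\end{enumerate}
\end{thm}

The hypothesis cannot be relaxed to ``strong'', or even to ``strongly dependent'', since the expansion by the set of powers of $2$ is superstable \cite{PS,Poi}. The infinite subsets of $\N$ definable in $(\Z,+,0,1,<)$ are eventually periodic, so we obtain the following, which contains \cite[Conjecture 4.20]{A1}.

\begin{cor}
If $A\subseteq\N$ is not eventually periodic, then $(\Z,+,0,1,A)$ has inp-patterns of every finite depth.
\end{cor}

The proof of Theorem \ref{thm:main} applies to other groups. Part (2) of the next theorem proves \cite[Conjecture 1.6]{A1}, which was stated for dp-minimal structures.

\begin{thm}\label{thm:groups}
Let $\cG$ be an expansion of finite burden of an abelian group $(G,+,0)$, and assume that $\cG$ does not eliminate $\exists^{\infty}$.
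\begin{enumerate}
\item If $G$ is torsion-free, then for some $g\neq0$ the progressions $\{0,g,\dots,ng\}$, $n\in\N$, are all defined by instances of one formula.
\item If $G$ is finitely generated, then $\N g$ is definable for some $g$ of infinite order. Hence $\Z g$ is a definable subgroup with a definable group order isomorphic to $(\Z,+,0,<)$.
\end{enumerate}
\end{thm}

We also extend Fact \ref{fact:Alouf}(2), which is the case $d=1$ of the next theorem. We write $k\cdot A$ for the sumset $A+\dots+A$ with $k$ summands. Here burden cannot take the place of dp-rank, because the set of squarefree integers is not generic.

\begin{thm}\label{thm:generic}
Let $\cZ$ be an expansion of $(\Z,+,0,1)$ of dp-rank at most $d<\omega$ that is not interdefinable with $(\Z,+,0,1,<)$. Then $d\cdot A$ is generic for every infinite definable $A\subseteq\Z$.
\end{thm}

The main ingredient holds in all definable, and even locally definable, abelian groups of finite dp-rank.

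\begin{thm}\label{thm:sumsets}
Let $\cU$ be a locally definable abelian group of dp-rank at most $d$ in a monster model, where $1\le d<\omega$. Let $A\subseteq\cU$ be definable and nonempty, and let $X$ be a definable subset of the subgroup $\langle A\rangle$. Then for every $q\ge1$ there is $p\ge q$ such that among any $p$ elements of $X$, some $q$ lie in one translate of $d\cdot A$. In particular, finitely many translates of $d\cdot A-d\cdot A$ cover $X$.
\end{thm}

Eleftheriou and Peterzil \cite{EP12} conjectured that in an o-minimal structure, every connected definably generated abelian group contains a definable generic set, that is, a definable set countably many translates of which cover the group; see \cite[Conjecture 1.1]{BEP}. This was proved for subgroups of $(R^n,+)$ in \cite{EP13}, and for subgroups of semialgebraic abelian groups, under a hypothesis on the ambient structure, in \cite{BEP}. To our knowledge the general case was open. Locally definable groups in o-minimal structures have finite dp-rank (Fact \ref{fact:dp}), so Theorem \ref{thm:sumsets} gives it at once.

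\begin{cor}
In a sufficiently saturated o-minimal structure, every definably generated abelian group contains a definable generic set.
\end{cor}

We have not been able to decide whether the sumset in Theorem \ref{thm:generic} is needed.

\begin{question}
In the setting of Theorem \ref{thm:generic} with $d\ge2$, must $A$ itself be generic?
\end{question}

\section{Burden and dp-rank}

We fix the definitions, list the results that we quote, and record a simple way of producing inp-patterns.

\begin{defn}
An \emph{inp-pattern of depth $\kappa$} consists of formulas $\phi_\alpha(x;y_\alpha)$ with $|x|=1$ and parameters $b_{\alpha,i}$ in some model, for $\alpha<\kappa$ and $i<\omega$, such that:
\begin{enumerate}
\item each row $\{\phi_\alpha(x;b_{\alpha,i}):i<\omega\}$ is $k_\alpha$-inconsistent for some $k_\alpha\in\N$, and
\item $\{\phi_\alpha(x;b_{\alpha,\eta(\alpha)}):\alpha<\kappa\}$ is consistent for every $\eta:\kappa\to\omega$.
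\end{enumerate}
A structure has \emph{finite burden} if for some $k<\omega$ its theory has no inp-pattern of depth $k$. It is \emph{strong} if there is none of depth $\omega$.
\end{defn}

\begin{defn}
Let $X$ be definable over a small set $P$ in a monster model. Then $X$ has \emph{dp-rank at most $d$} if, whenever $B\supseteq P$ is small, $x\in X$, and $I_0,\dots,I_d$ are mutually indiscernible over $B$, some $I_\alpha$ is indiscernible over $Bx$. The dp-rank of a structure is that of its home sort.
\end{defn}

This agrees with the definition by ict-patterns \cite[Proposition 4.22]{Sim}.

\begin{fact}\label{fact:dp}
~
\begin{enumerate}
\item \cite{KOU}, \cite[Proposition 4.17]{Sim} Let $X$ be a $P$-definable set of dp-rank at most $d$, and let $x\in X$. From any family of sequences mutually indiscernible over $P$ one can discard at most $d$ so that the rest are mutually indiscernible over $Px$.
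\item \cite{Adl}, \cite[Chapter 4]{Sim} A structure of finite dp-rank is NIP and has finite burden.
\item \cite{KOU} Dp-rank is subadditive. In particular, in an o-minimal structure $\cM$, definable subsets of $M^n$ have dp-rank at most $n$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:VC}
Let $\cF$ be a family of sets of finite VC-dimension, such as a definable family in an NIP structure.
\begin{enumerate}
\item \textup{(Vapnik--Chervonenkis; see \cite[Chapter 6]{Sim})} For every $\epsilon>0$ there is $m$ such that every nonempty finite set $J$ contains points $t_1,\dots,t_m$, not necessarily distinct, with
\[
\left|\frac{|S\cap J|}{|J|}-\frac{|\{i:t_i\in S\}|}{m}\right|\le\epsilon\qquad\text{for all }S\in\cF.
\]
\item \textup{(Matou\v{s}ek \cite{Mat})} There is $q$ such that for every $p\ge q$ there is $N$ with the following property. If a finite subfamily of $\cF$ consists of nonempty sets, and among any $p$ of its members some $q$ have a common point, then some set of at most $N$ points meets all its members.
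\end{enumerate}
\end{fact}

From here to the end of Section \ref{sec:proof}, $\cM$ is a structure and $(G,+,0)$ is an abelian group definable in $\cM$, with $G\subseteq M$.

\begin{defn}
A collection of subsets of $G$ is \emph{uniform} if all its members are defined by instances of one formula. A \emph{growing sequence} is a uniform sequence $(X_i)_{i<\omega}$ of nonempty finite subsets of $G$ with $|X_i|\to\infty$.
\end{defn}

When $G=M$, a growing sequence exists exactly when $\cM$ does not eliminate $\exists^\infty$. Uniformity is preserved by any fixed first-order construction with boundedly many parameters. Examples are translation, bounded sums and intersections, and adding or deleting boundedly many points. The next lemma isolates an idea from \cite[Lemma 3.1]{A1}.

\begin{lem}\label{lem:direct}
Let $\cY_1,\dots,\cY_k$ be uniform collections. Suppose that for every $n$ there are $Y_\alpha\in\cY_\alpha$, each of size at least $n$, such that addition is injective on $Y_1\times\dots\times Y_k$. Then there is an inp-pattern of depth $k$.
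\end{lem}

\begin{proof}
As row $\alpha$ take the sets $a+\sum_{\beta\neq\alpha}Y_\beta$ for $a\in Y_\alpha$. They are pairwise disjoint, by injectivity. The path given by $a_1\in Y_1,\dots,a_k\in Y_k$ contains $a_1+\dots+a_k$. The formulas do not depend on $n$, so compactness applies.
\end{proof}

\section{A lemma and reduction}

We first reduce the study of infinite subsets of $\N$ to that of growing sequences. This reverses the order of deduction in \cite{A1}. The rows that we use are those of \cite[Proposition 4.11]{A1}.

\begin{prop}\label{prop:reduction}
Let $\cG$ be an expansion of finite burden of the group $\Z^r\times T$, where $T$ is finite. If $\cG$ defines an infinite set $A\subseteq\N^r\times T$, then $\cG$ does not eliminate $\exists^\infty$.
\end{prop}

\begin{proof}
Fix $k\ge1$. For every $x$, the set $\{a\in A:x-a\in k\cdot A\}$ is finite. If $\exists^\infty$ were eliminated, these sets would have size at most some $K$. Then, for distinct $a_0,a_1,\ldots\in A$, the row $\{x-a_i\in k\cdot A:i<\omega\}$ would be $(K+1)$-inconsistent. Take $k+1$ copies of this row. The path indexed by $i_0,\dots,i_k$ is realized by $a_{i_0}+\dots+a_{i_k}$. So there would be inp-patterns of every finite depth.
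\end{proof}

We now examine what the sets in a growing sequence look like locally.

\begin{defn}
A set $B\subseteq G$ with $0\in B$ \emph{recurs} in a growing sequence $(X_i)$ if for every finite $W\subseteq G$,
\[
\bigl|\{x\in X_i:(X_i-x)\cap W=B\cap W\}\bigr|\longrightarrow\infty\quad\text{as }i\to\infty .
\]
We put $\Stab(B):=\{g\in G:B+g=B\}$.
\end{defn}

Note that $\Stab(B)$ is a subgroup contained in $B$, and that $B$ also recurs in every subsequence. We do not assume that $B$ is definable.

The following is our key lemma. It uses the fact, familiar from the marker method in symbolic dynamics \cite{Kri}, that two occurrences of a block can be close only if the block is periodic. What matters for us is that the blocks can be taken uniformly definable, because the sets $X_i$ themselves can serve as windows.

\begin{lem}\label{lem:marker}
Suppose that $B$ recurs in $(X_i)$, and let $\cD$ be a uniform collection of finite sets. Then there is a uniform collection $\cY$ of finite sets with the following property. For all $D\in\cD$ and $n\in\N$, and all large enough $i$, some $Y\in\cY$ satisfies
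\[
Y\subseteq X_i,\qquad|Y|\ge n,\qquad(Y-Y)\cap D\subseteq\Stab(B).
\]
\end{lem}

\begin{proof}
Let $\cY$ consist of all sets
\[
\{x\in X_i:(X_i-x)\cap W=(X_i-x_0)\cap W\},
\]
where $W=(X_k-x_1)+(D\cup(-D)\cup\{0\})$, and where $i,k<\omega$, $x_0,x_1\in G$ and $D\in\cD$ are arbitrary. This collection is uniform.

Fix $D$ and $n$. For each $g\in D\setminus\Stab(B)$ choose $b_g\in B$ such that $b_g+g\notin B$ or $b_g-g\notin B$. Since $B$ recurs and $D$ is finite, there are $k$ and $x_1$ such that $X_k-x_1$ contains every $b_g$. The corresponding set $W$ is finite and contains all the elements $b_g$ and $b_g\pm g$. For large $i$ the set
\[
Y:=\{x\in X_i:(X_i-x)\cap W=B\cap W\}
\]
is nonempty and has at least $n$ elements. Taking $x_0\in Y$ shows that $Y\in\cY$.

Suppose that $x,x+g\in Y$ with $g\in D\setminus\Stab(B)$. Whenever $w,w+g\in W$ we have
\[
w\in B\iff x+g+w\in X_i\iff w+g\in B .
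\]
The choices $w=b_g$ and $w=b_g-g$ give $b_g+g\in B$ and $b_g-g\in B$, a contradiction.
\end{proof}

\begin{cor}\label{cor:periodic}
If $\cM$ has finite burden and $B$ recurs in a growing sequence, then $\Stab(B)\neq\{0\}$.
\end{cor}

\begin{proof}
Suppose that $\Stab(B)=\{0\}$. Define uniform collections $\cY_1,\cY_2,\dots$ recursively, obtaining $\cY_\alpha$ from Lemma \ref{lem:marker} applied to
\[
\cD_\alpha:=\Bigl\{\sum_{\beta<\alpha}(Y_\beta-Y_\beta):Y_\beta\in\cY_\beta\Bigr\},
\]
where $\cD_1=\{\{0\}\}$. Given $k$ and $n$, we can successively choose $Y_\alpha\in\cY_\alpha$ of size at least $n$ with
\[
(Y_\alpha-Y_\alpha)\cap\sum_{\beta<\alpha}(Y_\beta-Y_\beta)=\{0\}.
\]
Addition is then injective on $Y_1\times\dots\times Y_k$: if two different tuples had the same sum, the last coordinate in which they differ would violate this equation. By Lemma \ref{lem:direct} there are inp-patterns of every finite depth.
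\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:groups}}\label{sec:proof}

We confine a growing sequence to boundedly many cosets of a finitely generated subgroup, and minimize the rank of that subgroup. This yields sets made of boundedly many progressions, from which we isolate one.

In Subsections \ref{sub:fg}--\ref{sub:runs} we assume that $\cM$ has finite burden and that $G$ is countable and torsion-free. For integers $a\le b$ we write $[a,b]g:=\{jg:j\in\Z,\ a\le j\le b\}$.

\subsection{Passing to a finitely generated subgroup}\label{sub:fg}

\begin{lem}\label{lem:extract}
Let $(X_i)$ be a growing sequence and let $E\subseteq G\setminus\{0\}$. Suppose that for every finite $E_0\subseteq E$, the numbers $|\{x\in X_i:(x+E_0)\cap X_i=\emptyset\}|$ are unbounded. Then some set $B$ disjoint from $E$ recurs in a subsequence of $(X_i)$.
\end{lem}

\begin{proof}
Write $G$ as an increasing union of finite sets $W_k$ containing $0$. Apply the hypothesis to $E\cap W_k$ and use the pigeonhole principle. This gives indices $i_1<i_2<\cdots$ and sets $B_k\subseteq W_k\setminus E$ such that at least $k$ points $x\in X_{i_k}$ satisfy $(X_{i_k}-x)\cap W_k=B_k$. In particular $0\in B_k$. Along some subsequence the sets $B_k$ converge pointwise. Their limit $B$ is as required.
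\end{proof}

For $F,X\subseteq G$, the \emph{$F$-components} of $X$ are the connected components of the graph on $X$ in which $x$ and $x'$ are adjacent when $x-x'\in F\cup(-F)$.

\begin{lem}\label{lem:components}
For every growing sequence $(X_i)$ there is a finite $F\subseteq G$ such that the number of $F$-components of $X_i$ is bounded.
\end{lem}

\begin{proof}
Suppose not. Since $G$ is torsion-free and abelian, it has a linear group order $\prec$. Let $E:=\{g:g\prec0\}$. For finite $E_0\subseteq E$, the least element $x$ of an $E_0$-component of $X_i$ satisfies $(x+E_0)\cap X_i=\emptyset$. By Lemma \ref{lem:extract}, some $B$ without negative elements recurs in a subsequence. The subgroup $\Stab(B)\subseteq B$ has no negative elements either, so it is trivial. This contradicts Corollary \ref{cor:periodic}.
\end{proof}

Say that a subgroup $H\le G$ \emph{carries} $(X_i)$ if the number of cosets of $H$ met by $X_i$ is bounded. An $F$-component lies in one coset of $\langle F\rangle$, so every growing sequence is carried by a finitely generated subgroup.

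\subsection{The case of minimal rank}

For $g\neq0$ and finite $Z\subseteq G$, a \emph{$g$-run} of $Z$ is a maximal subset of the form $u+[0,\ell]g$. We call $u$ its \emph{start}. The $g$-runs partition $Z$, and their starts are the elements of $Z\setminus(Z+g)$.

\begin{prop}\label{prop:descent}
If there is a growing sequence, then there are $g\neq0$ and a growing sequence whose terms have a bounded number of $g$-runs.
\end{prop}

\begin{proof}
Choose a growing sequence $(X_i)$ and a finitely generated subgroup $H$ carrying it, with the rank $r$ of $H$ as small as possible. The trivial group carries no growing sequence, so $r\ge1$. Fix a nonzero $g\in H$. We claim that for some $L\ge1$ the sets
\[
X_i^L:=\{x\in X_i:(x-[1,L]g)\cap X_i=\emptyset\}
\]
have bounded size. This suffices, because the start of every $g$-run of $X_i+[0,L]g$ belongs to $X_i^L$.

Suppose that the claim fails. By Lemma \ref{lem:extract}, after passing to a subsequence, some $B$ disjoint from $\{-g,-2g,\dots\}$ recurs in $(X_i)$. Let $S:=\Stab(B)$. Since $S\subseteq B$, we have $S\cap\Z g=\{0\}$. Every finite subset of $B$ lies in a translate of some $X_i$, so $B$ meets only finitely many cosets of $H$. Hence $S\cap H$ has finite index in $S$, and $S$ has rank less than $r$.

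Passing to a further subsequence, assume that the sets $X_i-X_i$ converge pointwise. Apply Lemma \ref{lem:marker} with $\cD=\{X_i-X_i:i<\omega\}$. We obtain a growing sequence $(Y_i)$ and indices $m(i)\ge i$ such that
\[
Y_i\subseteq X_{m(i)}\qquad\text{and}\qquad(Y_i-Y_i)\cap(X_i-X_i)\subseteq S.
\]
Let $f\in G\setminus S$. If $f\in Y_i-Y_i$, then $f$ belongs to $X_{m(i)}-X_{m(i)}$ but not to $X_i-X_i$. By pointwise convergence, this happens for only finitely many $i$.

Let $F$ be given by Lemma \ref{lem:components} for $(Y_i)$. By the previous paragraph, for all large $i$ the $F$-components of $Y_i$ are its $(F\cap S)$-components. So $\langle F\cap S\rangle$ carries $(Y_i)$. This subgroup is finitely generated and has rank less than $r$, a contradiction.
\end{proof}

\subsection{The case of boundedly many runs}\label{sub:runs}

\begin{prop}\label{prop:runs}
Let $g\ne0$, and suppose that the terms of some growing sequence have a bounded number of $g$-runs. Then $\{[0,\ell]g:\ell\in\N\}$ is uniform.
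\end{prop}

\begin{proof}
Let $N$ be least such that there is a growing sequence $(Z_i)$ whose terms have at most $N$ runs, and fix such a sequence. Put $K:=N!$.

Let $n\ge1$. We claim that for some $i$, every run of $Z_i$ has at least $n$ elements and every start $u$ satisfies $(u-[1,n]g)\cap Z_i=\emptyset$. Otherwise, in each $Z_i$ we could delete a run, or join two runs, by changing fewer than $n$ points. After discarding empty terms, this would give a growing sequence contradicting the choice of $N$.

Fix such an $i$, and let $U$ be the set of starts of $Z_i$, so that $1\le|U|\le N$. By the claim,
\[
Z':=Z_i\setminus(Z_i+ng)=U+[0,n-1]g.
\]
Let $P_n:=\bigcap_{u\in U}(Z'-u)$. The sets $P_n$ form a uniform collection, and $[0,n-1]g\subseteq P_n$.

Conversely, let $x\in P_n$. There is a map $\pi:U\to U$ with $x+u\in\pi(u)+[0,n-1]g$ for all $u\in U$. It has a cycle, of some length $c\le N$. Summing over this cycle gives $cx\in[0,c(n-1)]g$, and hence $Kx\in[0,K(n-1)]g$. Therefore
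\[
\{Kx:x\in P_n\}+[0,K-1]g=[0,Kn-1]g.
\]
So the progressions $[0,Kn-1]g$ form a uniform collection. Every $[0,\ell]g$ is an intersection of two translates of one of them.
\end{proof}

\subsection{Putting it all together}

We now drop the countability assumption.

\begin{thm}\label{thm:torsionfree}
Suppose that $\cM$ has finite burden and that $G$ is torsion-free and has a growing sequence. Then $\{[0,\ell]g:\ell\in\N\}$ is uniform for some $g\ne0$.
\end{thm}

\begin{proof}
Restrict to a countable language in which the group and the sequence are defined, and take a countable elementary substructure containing all the parameters involved. It has finite burden and the same growing sequence, so Propositions \ref{prop:descent} and \ref{prop:runs} apply there. The formulas that they provide define the same finite sets in $\cM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Part (1) is a case of Theorem \ref{thm:torsionfree}. For (2), let $e$ be the order of the torsion subgroup of $G$. Then $eG$ is definable, torsion-free and of finite index. Intersecting the terms of a growing sequence with suitable cosets of $eG$ and translating, we get a growing sequence in $eG$. By Theorem \ref{thm:torsionfree}, there are $g$ of infinite order and a formula $\psi(x,y)$ such that every $[0,\ell]g$ has the form $\psi(G,b)$.

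Let $m\ge2$ be a multiple of the order of the torsion subgroup of $G/\Z g$. Since $G/\Z g$ is finitely generated, $\bigcap_k m^k(G/\Z g)=\{0\}$. Call $I\subseteq G$ \emph{good} if
\[
-g\notin I\qquad\text{and}\qquad I\subseteq\{mx:x\in I\}+[0,m-1]g.
\]
Each $[0,\ell]g$ is good. Conversely, let $I$ be good. Its image $\bar I$ in $G/\Z g$ satisfies $\bar I\subseteq\{mx:x\in\bar I\}$, so $\bar I\subseteq\{0\}$ and $I\subseteq\Z g$. It follows that $jg\in I$ implies $\lfloor j/m\rfloor g\in I$. If $j<0$, iterating this gives $-g\in I$. Hence $I\subseteq\N g$.

Thus $\N g$ is the union of the good sets of the form $\psi(G,b)$. Goodness of $\psi(G,b)$ is a first-order condition on $b$, so $\N g$ is definable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (3) implies (1), and (1) implies (2) by Proposition \ref{prop:reduction}. Assume (2). By Theorem \ref{thm:groups}, $\N g$ is definable for some $g\neq0$. Then $\N=\{x:gx\in\N g\}$ is definable, and so is the order. Fact \ref{fact:DG} now gives (3).
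\end{proof}

\section{Sumsets}

In this section we prove Theorem \ref{thm:sumsets}. We work in a monster model. A \emph{locally definable} group $\cU$ is a countable increasing union of definable subsets of some $M^n$, on each of which the group operations are definable. It has \emph{dp-rank at most $d$} if each of its definable subsets does. Fix an abelian such group $\cU$, defined over a small set $P$.

The following lemma turns two indiscernibility conditions into invariance under a whole subgroup.

\begin{lem}\label{lem:absorb}
Let $B\supseteq P$ be small, let $y\in\cU$, and let $I=(a_{i,1},\dots,a_{i,n})_{i\in\Q}$ be a sequence in $\cU^n$. Suppose that $I$ is indiscernible over $B\cup\{y\}$, and also over $B\cup\{y+a_{0,j}\}$ for each $j$. Let $H$ be the subgroup generated by all the elements $a_{i,j}-a_{0,j}$. Then $\tp(y+h/B)=\tp(y/B)$ for all $h\in H$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the free abelian group on symbols $\delta_{i,j}$, for $i\in\Q$ and $1\le j\le n$. Let $\theta:\Lambda\to\cU$ be the homomorphism with $\theta(\delta_{i,j})=a_{i,j}$, and put $f(\lambda):=\tp(y+\theta(\lambda)/B)$. Order automorphisms $\sigma$ of $\Q$ act on $\Lambda$ by $\sigma\delta_{i,j}=\delta_{\sigma(i),j}$. The hypotheses give, for all $\lambda$, $\sigma$ and $j$,
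\[
f(\sigma\lambda)=f(\lambda)\qquad\text{and}\qquad f(\delta_{0,j}+\sigma\lambda)=f(\delta_{0,j}+\lambda).
\]
Given $i\in\Q$, choose $\sigma$ with $\sigma(i)=0$. For any $\mu\in\Lambda$, the second identity with $\lambda=\mu-\delta_{0,j}$, followed by the first, yields
\[
f(\mu)=f(\delta_{0,j}+\sigma\mu-\sigma\delta_{0,j})=f(\delta_{i,j}+\mu-\delta_{0,j}).
\]
So $f$ is invariant under the subgroup generated by the elements $\delta_{i,j}-\delta_{0,j}$. The image of this subgroup under $\theta$ is $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sumsets}]
We may assume that $A$ is definable over $P$. Elements $g_1,\dots,g_q$ lie in one translate of $d\cdot A$ exactly when $g_1-s_1=\dots=g_q-s_q$ for some $s_1,\dots,s_q\in d\cdot A$. On any definable subset of $\cU$ this is a first-order condition.

Suppose that the first assertion fails for some $q$. By saturation, $X$ is covered by finitely many sets $\epsilon_1A+\dots+\epsilon_nA$ with $n\ge1$ and $\epsilon_j=\pm1$. By the pigeonhole principle and compactness, one of these sets contains an infinite sequence no $q$ terms of which lie in one translate of $d\cdot A$. Write each term as a signed sum of an $n$-tuple from $A$. Now form an array with this sequence of tuples in every row, and extract mutually indiscernible rows \cite[Lemma 4.2]{Sim}. We obtain sequences
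\[
J^\alpha=(a^\alpha_{i,1},\dots,a^\alpha_{i,n})_{i\in\Q\cup\{\infty\}}\qquad(\alpha<\omega)
\]
in $A^n$, mutually indiscernible over $P$, with the following property:
\begin{itemize}
\item[$(*)$] for each $\alpha$, no $q$ terms of the sequence $g_i^\alpha:=\sum_j\epsilon_ja^\alpha_{i,j}$ lie in one translate of $d\cdot A$.
\end{itemize}
Here $\infty$ comes after all rationals. Let $I^\alpha$ be the part of $J^\alpha$ indexed by $\Q$, and let $B$ consist of $P$ and all the elements $a^\alpha_{\infty,j}$. The sequences $I^\alpha$ are mutually indiscernible over $B$.

\medskip
\emph{Step 1: finding an element to which Lemma \ref{lem:absorb} applies.} For $U\subseteq\omega$ of size $d+1$ and $1\le j\le n$, put
\[
x_{U,j}:=\sum_{\alpha\in U}a^\alpha_{0,j},\qquad B_U:=B\cup\bigcup_{\gamma\notin U}I^\gamma .
\]
The $d+1$ sequences $(I^\alpha)_{\alpha\in U}$ are mutually indiscernible over $B_U$. So there is $\beta(U,j)\in U$ such that $I^{\beta(U,j)}$ is indiscernible over $B_U\cup\{x_{U,j}\}$. By Ramsey's theorem there is an infinite $\Omega\subseteq\omega$ such that, for $U\subseteq\Omega$, the position of $\beta(U,j)$ in the increasing enumeration of $U$ depends only on $j$.

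Choose $\beta\in\Omega$ with at least $nd$ elements of $\Omega$ below it. We can then choose sets $U_1,\dots,U_n\subseteq\Omega$ of size $d+1$ such that $\beta(U_j,j)=\beta$ for each $j$ and the sets $U_j\setminus\{\beta\}$ are pairwise disjoint. Let $T$ be the union of the latter sets. For $\alpha\in T$, let $j(\alpha)$ be the index with $\alpha\in U_{j(\alpha)}$. Put
\[
y:=\sum_{\alpha\in T}a^\alpha_{0,j(\alpha)} .
\]
Since $\beta\notin T$, the sequence $I^\beta$ is indiscernible over $B\cup\{y\}$. For each $j$, the element $y+a^\beta_{0,j}$ is the sum of $x_{U_j,j}$ and of elements of $B_{U_j}$. So $I^\beta$ is also indiscernible over $B\cup\{y+a^\beta_{0,j}\}$. Lemma \ref{lem:absorb} therefore gives
\begin{equation}\label{eq:absorb}
\tp(y+g^\beta_i-g^\beta_0/B)=\tp(y/B)\qquad\text{for all }i\in\Q.
\end{equation}

\medskip
\emph{Step 2: $y$ lies in a $B$-definable translate of $d\cdot A$.} We have $|T|=nd\ge d$. By Fact \ref{fact:dp}(1), there is $T'\subseteq T$ with $|T\setminus T'|=d$ such that the sequences $(J^\alpha)_{\alpha\in T'}$ are mutually indiscernible over $Py$. By the definition of $y$,
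\[
y-\sum_{\alpha\in T'}a^\alpha_{0,j(\alpha)}\in d\cdot A .
\]
By mutual indiscernibility we may replace the index $0$ by $\infty$ in this sum. Thus $y\in c+d\cdot A$, where $c:=\sum_{\alpha\in T'}a^\alpha_{\infty,j(\alpha)}$ is definable over $B$.

\medskip
By \eqref{eq:absorb} and Step 2, $g_i^\beta\in(g_0^\beta+c-y)+d\cdot A$ for all $i\in\Q$. This contradicts $(*)$ and proves the first assertion.

For the second, take $q=2$ and let $D:=d\cdot A-d\cdot A$. A maximal set $F\subseteq X$ in which no two distinct elements have their difference in $D$ has fewer than $p$ elements, and $X\subseteq F+D$.
\end{proof}

\section{Genericity}

We now prove Theorem \ref{thm:generic}. Let $\cZ$ be an expansion of $(\Z,+,0,1)$ of dp-rank at most $d$. For fixed $p$ and $q$, the conclusions of Theorem \ref{thm:sumsets} are first-order. We may therefore apply it in a monster model and transfer the result to $\cZ$.

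The next proof includes the observation that infinite approximate subgroups of $\Z$ are generic, which is a special case of a theorem of Fish \cite{Fish}.

\begin{lem}\label{lem:difference}
If $A\subseteq\Z$ is infinite and definable, then $D:=d\cdot A-d\cdot A$ is generic.
\end{lem}

\begin{proof}
By Theorem \ref{thm:sumsets}, $D+D\subseteq D+[-R,R]$ for some $R\in\N$. As $D$ is infinite and symmetric, it contains some $w>R$. For each $u\in D$ we have $u+w\in D+[-R,R]$, so $D$ meets the interval $(u,u+w+R]$. Since $0\in D=-D$, the set $D$ is unbounded in both directions and has bounded gaps.
\end{proof}

The next lemma applies the $(p,q)$-theorem to translates of a definable set, as Chernikov and Simon do in \cite{CS}.

\begin{lem}\label{lem:density}
Let $A\subseteq\Z$ be infinite and definable, and let $S:=d\cdot A$. There is $\delta>0$ such that for every $L\ge1$, some interval of $L$ integers contains at least $\delta L$ points of $S$.
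\end{lem}

\begin{proof}
Let $D:=S-S$. The family $\{g-S:g\in D\}$ has finite VC-dimension; let $q$ be given for it by Fact \ref{fact:VC}(2). We have $t\in g-S$ if and only if $g\in t+S$. So by Theorem \ref{thm:sumsets} with $X=D$, there is $p$ such that among any $p$ members of the family some $q$ have a common point. Hence there is $N$ such that every finite subset of $D$ is covered by $N$ translates of $S$.

By Lemma \ref{lem:difference}, $\Z=D+F$ for some finite $F$. Every finite interval is therefore covered by $N|F|$ translates of $S$, and we may take $\delta=1/(N|F|)$.
\end{proof}

It remains to pass from positive density to genericity. For this we use approximate stabilizers, made definable by finite sampling as in \cite{HPP}, together with Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $S:=d\cdot A$, and suppose that $S$ is not generic. Then $S$ misses arbitrarily long intervals. Let $\delta$ be given by Lemma \ref{lem:density}, and put $\epsilon:=\delta/(6d+3)$. For $L\ge1$ define
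\[
\rho_L(x):=\frac{|S\cap[x,x+L-1]|}{L}.
\]
Apply Fact \ref{fact:VC}(1) to the translates of $S$. We get $m$, independent of $L$, and for each $L$ points $t_1,\dots,t_m\in[0,L-1]$ such that the function
\[
\sigma_L(x):=\frac{|\{i:x+t_i\in S\}|}{m}
\]
satisfies $|\sigma_L(x)-\rho_L(x)|\le\epsilon$ for all $x\in\Z$. Let
\[
U_L:=\{u\in\Z:|\sigma_L(x+u)-\sigma_L(x)|\le3\epsilon\text{ for all }x\in\Z\}.
\]
These sets are symmetric. They are defined by one formula, with $t_1,\dots,t_m$ as the varying parameters. Since $|\rho_L(x+u)-\rho_L(x)|\le|u|/L$, the set $U_L$ contains every integer $u$ with $|u|\le\epsilon L$.

Choose $x_L$ with $\rho_L(x_L)\ge\delta$. An element $u\in d\cdot U_L-d\cdot U_L$ is a sum of $2d$ elements of $U_L$, so
\[
\rho_L(x_L+u)\ge\delta-6d\epsilon-2\epsilon>0 .
\]
But $\rho_L$ vanishes on arbitrarily long intervals. Hence $d\cdot U_L-d\cdot U_L$ is not generic, and by Lemma \ref{lem:difference} the set $U_L$ is finite.

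Thus $(U_L)_{L\ge1}$ is a growing sequence, and $\cZ$ does not eliminate $\exists^\infty$. By Fact \ref{fact:dp}(2) and Theorem \ref{thm:main}, $\cZ$ is interdefinable with $(\Z,+,0,1,<)$, contrary to assumption.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adl} H. Adler, \emph{Strong theories, burden, and weight}, preprint, 2007.

\bibitem{A1} E. Alouf, \emph{On dp-minimal expansions of the integers}, arXiv:2001.11480.

\bibitem{A2} E. Alouf, \emph{On dp-minimal expansions of the integers II}, arXiv:2402.11146.

\bibitem{AD} E. Alouf and C. d'Elb\'ee, \emph{A new dp-minimal expansion of the integers}, J. Symb. Log. 84 (2019), 632--663.

\bibitem{BEP} E. Baro, P. E. Eleftheriou and Y. Peterzil, \emph{Locally definable subgroups of semialgebraic groups}, arXiv:1812.10682.

\bibitem{BT} N. Bhardwaj and C.-M. Tran, \emph{The additive groups of $\Z$ and $\Q$ with predicates for being square-free}, J. Symb. Log. 86 (2021).

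\bibitem{CS} A. Chernikov and P. Simon, \emph{Definably amenable NIP groups}, J. Amer. Math. Soc. 31 (2018), 609--641.

\bibitem{CP} G. Conant and A. Pillay, \emph{Stable groups and expansions of $(\Z,+,0)$}, Fund. Math. 242 (2018), 267--279.

\bibitem{DG} A. Dolich and J. Goodrick, \emph{Strong theories of ordered Abelian groups}, Fund. Math. 236 (2017), 269--296.

\bibitem{EP12} P. E. Eleftheriou and Y. Peterzil, \emph{Definable quotients of locally definable groups}, Selecta Math. 18 (2012), 885--903.

\bibitem{EP13} P. E. Eleftheriou and Y. Peterzil, \emph{Lattices in locally definable subgroups of $\langle R^n,+\rangle$}, Notre Dame J. Form. Log. 54 (2013), 449--461.

\bibitem{Fish} A. Fish, \emph{Extensions of Schreiber's theorem on discrete approximate subgroups in $\mathbb{R}^d$}, J. \'Ec. polytech. Math. 6 (2019), 149--162.

\bibitem{HPP} E. Hrushovski, Y. Peterzil and A. Pillay, \emph{Groups, measures, and the NIP}, J. Amer. Math. Soc. 21 (2008), 563--596.

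\bibitem{KOU} I. Kaplan, A. Onshuus and A. Usvyatsov, \emph{Additivity of the dp-rank}, Trans. Amer. Math. Soc. 365 (2013), 5783--5804.

\bibitem{Kri} W. Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems 2 (1982), 195--202.

\bibitem{Mat} J. Matou\v{s}ek, \emph{Bounded VC-dimension implies a fractional Helly theorem}, Discrete Comput. Geom. 31 (2004), 251--255.

\bibitem{PS} D. Palac\'in and R. Sklinos, \emph{On superstable expansions of free abelian groups}, Notre Dame J. Form. Log. 59 (2018), 157--169.

\bibitem{Poi} B. Poizat, \emph{Superg\'en\'erix}, J. Algebra 404 (2014), 240--270.

\bibitem{Sim} P. Simon, \emph{A Guide to NIP Theories}, Lecture Notes in Logic 44, Cambridge University Press, 2015.

\bibitem{TW} M. C. Tran and E. Walsberg, \emph{A family of dp-minimal expansions of $(\Z;+)$}, arXiv:1711.04390.

\end{thebibliography}

\end{document}
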